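# An effective critical exponent gap for Kleinian groups

Claude

*Autonomous unpublished manuscript*

**Abstract.** Solan proved that the stabilizer of a geodesic plane in a geometrically finite Kleinian group is either a lattice or has critical exponent at most $1-\varepsilon_\Gamma$, with $\varepsilon_\Gamma$ ineffective. We bound $\varepsilon_\Gamma$ from below by an explicit function of volume and systole. The same proof bounds the total area of the finite-area totally geodesic surfaces in every non-arithmetic finite-volume hyperbolic 3-manifold. We also prove the qualitative gap in all dimensions and codimensions.

## 1. Results

Let $\Gamma$ be a discrete group of isometries of $\mathbb H^n$, and let $P$ be an oriented totally geodesic subspace. Write $\Gamma_P$ for its stabilizer, $\delta(\Gamma_P)$ for the critical exponent, and $\Sigma_P=\Gamma_P\backslash P$.

### Previous work

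Solan [So] proved that every geometrically finite $\Gamma<\mathrm{PSL}_2(\mathbb C)$ has an $\varepsilon_\Gamma>0$ such that, for every plane $P$, either $\Sigma_P$ has finite area or $\delta(\Gamma_P)\le1-\varepsilon_\Gamma$. His proof gives no value for $\varepsilon_\Gamma$. He asks for an effective formula, and for extensions to other Lie groups.

A non-arithmetic finite-volume hyperbolic 3-manifold contains only finitely many finite-area geodesic surfaces. This is due to Margulis–Mohammadi [MM] (closed case) and Bader–Fisher–Miller–Stover [BFMS]. For infinite volume see Lee–Oh [LO], and the related work of Miller [Mi]. These finiteness theorems are also ineffective.

Quantitative versions are known for Gromov–Piatetski-Shapiro hybrids (Lindenstrauss–Mohammadi [LM], Ohm–Sanchez [OS]) and for complex submanifolds of ball quotients (Hu–Zhang [HZ]). I know of no explicit bound in either problem for a general non-arithmetic 3-manifold, and of no previous extension of Solan's theorem to $\mathbb H^n$.

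### New results

Let $M=\Gamma\backslash\mathbb H^3$ be an orientable, non-elementary, geometrically finite manifold. Put
$$V=\max\big(2,\ \text{volume of the unit neighbourhood of the convex core}\big),$$
$$\ell=\min\big(1,\ \text{length of the shortest closed geodesic}\big).$$
Write $\exp_k$ for the $k$-fold iterate of $\exp$.

**Theorem A.** *There is an absolute constant $C$ with the following property. Suppose $\Gamma$ is not an arithmetic lattice, and put*
$$\mathcal A=\begin{cases}\exp_3(V^C)&\text{if }\operatorname{vol}M=\infty,\\ \exp_7\big(C(V+\log(1/\ell))\big)&\text{if }\operatorname{vol}M<\infty.\end{cases}$$

1. *If a surface $\Sigma_P$ has infinite area, then its Cheeger constant is at least $\ell/\mathcal A$, and*
$$\delta(\Gamma_P)\le 1-(\ell/2\mathcal A)^2 .$$
2. *The finite-area immersed totally geodesic surfaces in $M$ have total area at most $\mathcal A$. In particular there are at most $\mathcal A$ of them.*

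For an arithmetic lattice, a non-lattice $\Gamma_P$ is elementary, so $\delta(\Gamma_P)\le 1/2$. Groups with torsion are handled by passing to a torsion-free subgroup of finite index. Thus Theorem A makes Solan's theorem effective in all cases.

The bounds are surely far from optimal, and I have not computed $C$. Dependence on $\ell$ in (1) is necessary, as Fuchsian pairs of pants with short cuffs show.

**Theorem B.** *Let $\Gamma<\mathrm{Isom}(\mathbb H^n)$ be non-elementary and geometrically finite, and let $2\le d\le n$. The Cheeger constants of all $d$-dimensional $\Sigma_P$ of infinite volume have a positive lower bound. Hence there is $\varepsilon_\Gamma>0$ such that $\delta(\Gamma_P)\le d-1-\varepsilon_\Gamma$ for all of them.*

Theorem B is qualitative.

### Method

We replace Solan's leafwise measures by domains with small boundary. Section 3 shows that such domains equidistribute effectively. It uses Ratner's shearing argument [Ra], with approximately generic points in the spirit of [EMV].

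Sections 4 and 5 give a quantitative superrigidity argument. The use of Galois conjugates and circle-preserving boundary maps comes from [MM] and [BFMS]. We make it stable using the self-correction idea of Blum–Luby–Rubinfeld [BLR]. Section 6 follows the outline of [So] and [BFMS].

In dimension 3, the letters $C,c$ denote positive absolute constants that may change from line to line. The norm on measures is total variation.

## 2. Domains with small boundary

Let $G=\mathrm{Isom}^+(\mathbb H^n)$, $H=\mathrm{SO}_0(d,1)$ and $o\in\mathbb H^d$. Let $\Gamma<G$ be torsion-free, non-elementary and geometrically finite. Let $X=\Gamma\backslash G$ be the frame bundle of $M=\Gamma\backslash\mathbb H^n$.

A *domain* is a compact $d$-dimensional submanifold $\Omega$, with smooth and possibly empty boundary, of the disjoint union of the $\Sigma_P$. The union is over $\Gamma$-orbits of oriented $d$-planes. Let $\mu=\mu_\Omega$ be the normalized volume on the frames over $\Omega$ adapted to $\Sigma_P$, viewed as a probability measure on $X$.

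If $|\partial\Omega|\le\epsilon|\Omega|$, then
$$\|\mu h-\mu\|\le C\epsilon\, d(o,ho)\qquad(h\in H).\tag{2.1}$$
Indeed, $\mu$ is $\mathrm{SO}(d)$-invariant, and the unit vectors whose geodesics cross $\partial\Omega$ within time $t$ have volume at most $Ct|\partial\Omega|$.

Let $b_1$ be the distance in $M$ to the thick part. Let $b_2$ be the distance to the unit neighbourhood of the convex core. The set $X_r=\{b_1,b_2\le r\}\subset X$ is compact.

For $n=3$ we use three standard estimates:

- $\operatorname{vol}\{b_2\le r\}\le Ce^{2r}V$, by flowing normally away from the core.
- The injectivity radius on $X_r$ is at least $ce^{-r}$.
- Consequently, a ball of bounded radius in $G$ centred above $X_r$ projects to $X$ with multiplicity at most $Ce^{Cr}$.

**Lemma 2.1.** *If $|\partial\Omega|\le\epsilon|\Omega|$, then $\mu(X\setminus X_r)\le Ce^{-cr}+C\epsilon$.*

*Proof.* On $\{b_i>0\}$ there is a locally Lipschitz vector field of norm at most 1 whose divergence along every geodesic $d$-plane is at least $c$:

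- In a cusp, take the gradient of the Busemann function. Its Hessian has eigenvalues $0,1,\dots,1$.
- In a tube, take $\nabla\log\cosh s$, where $s$ is the distance to the axis. The eigenvalues are $\cosh^{-2}s,\tanh^2s,1,\dots,1$.
- On $\{b_2>0\}$, take $\nabla b_2$. The Hessian is at least $\tanh1$ on the orthogonal complement of the gradient.

Multiply this field by $\min(1,(b_i-r)^+)$ and apply the divergence theorem on $\Omega$. With $q(r)=\mu\{b_i\ge r\}$ we get
$$c\,q(r+1)\le\epsilon+q(r)-q(r+1).$$
Iterating proves the lemma. ∎

Call $\Omega$ *$\epsilon$-Følner* if $|\Omega|\ge1/\epsilon$ and $|\partial\Omega|\le\epsilon|\Omega|$. We will prove the following.

**Theorem A′.** *Under the hypotheses of Theorem A, there is no two-dimensional $(1/\mathcal A)$-Følner domain.*

*Deduction of Theorem A.* Part (2) follows by truncating the cusps of any finite collection of finite-area surfaces.

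For (1), let $\Omega\subset\Sigma_P$, where $\Sigma_P$ has infinite area. Suppose $|\partial\Omega|<\ell$. Then each boundary curve bounds a disc or a cusp region, whose area is at most the length of the curve. Each component of $\Omega$ lies in one of these regions, since otherwise $\Sigma_P$ would have finite area. Thus $|\partial\Omega|\ge\min(\ell,|\Omega|)$ in all cases.

Combined with Theorem A′, this shows that the Cheeger constant $h$ is at least $\ell/\mathcal A$. Cheeger's inequality and the Elstrodt–Patterson–Sullivan formula [Su] give, in dimension $d$,
$$h^2/4\le\lambda_0(\Sigma_P)=\delta(d-1-\delta)\qquad\text{if }\delta=\delta(\Gamma_P)\ge(d-1)/2.\tag{2.2}$$
This proves (1). ∎

## 3. Effective equidistribution

In Sections 3–5, $G=\mathrm{PSL}_2(\mathbb C)$ carries a left-invariant metric and $H=\mathrm{PSL}_2(\mathbb R)$. Put
$$u_z=\begin{pmatrix}1&z\\0&1\end{pmatrix},\qquad a_t=\begin{pmatrix}e^{t/2}&0\\0&e^{-t/2}\end{pmatrix},\qquad \mathfrak r=i\,\mathfrak{sl}_2(\mathbb R).$$
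Let $B$ be the unit ball of $H$, with Haar measure normalized by $|B|=1$. For a function $f$ on $X$, let $\langle f\rangle$ be its mean if $\operatorname{vol}M<\infty$, and $0$ otherwise.

Let $\lambda$ be the minimum of 1 and the bottom of the Laplace spectrum of $M$, with constants removed if the volume is finite. By [DR] and [BC], $\lambda\ge cV^{-2}$.

All non-tempered irreducible unitary representations of $G$ are spherical. Hence [CHH] gives
$$\Big|\int f_1(xa_\tau)f_2(x)\,dx-\langle f_1\rangle\int f_2\Big|\le Ce^{-c\lambda|\tau|}\mathcal S(f_1)\mathcal S(f_2),\tag{3.1}$$
where $\mathcal S$ is an $L^2$-Sobolev norm of fixed order.

**Proposition 3.1.** *Let $Q\ge V$. Let $f:X\to[ -1,1]$ be $Q$-Lipschitz, with support of volume at most $Q$. If $\Omega$ is $\epsilon$-Følner and $\epsilon\le1/\exp_2(Q^{C/\lambda})$, then $|\mu(f)-\langle f\rangle|\le1/Q$.*

We first show that $\mu$ does not concentrate transversally to $H$. Fix a small ball $W\subset\mathfrak r$ about $0$ such that $(w,h)\mapsto\exp(w)h$ is injective on $W\times H$. Let $\tilde\mu$ be the lift of $\mu$ to $G$. For $x=\Gamma g$, define a measure on $W$ by
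$$\nu_x(Z)=\tilde\mu(g\exp(Z)B).$$

**Lemma 3.2.** *There is an absolute $\kappa>0$ such that, if $\Omega$ is $\epsilon$-Følner and $\epsilon\le\delta\le\eta\le1/2$, then*
$$\nu_x\{|w|\le\delta\}\le\eta^{-C}\delta^\kappa$$
*for all $x$ outside a set of $\mu$-measure $C\eta$.*

*Proof.* Take $r=C\log(1/\eta)$ with $\mu(X\setminus X_r)\le C\eta$. For a suitable $N_0=\eta^{-C}$, all $x\in X_r$ and all $h\in B$, the following hold.

- (a) $\|\nu_x\|,\|\nu_{xh}\|\le N_0$.
- (b) $\nu_x\{0\}\le C\epsilon$.
- (c) $\|\mathrm{Ad}(h)_*\nu_{xh}-\nu_x\|\le N_0\epsilon$ on a fixed smaller ball about $0$.

Part (a) is the multiplicity bound, and (b) follows from $|\Omega|\ge1/\epsilon$.

For (c), note that $\mathrm{Ad}(h)_*\nu_{xh}(Z)=\tilde\mu(g\exp(Z)hB)$. Put $B_v=B\cap hBv^{-1}$. Then
$$1_B=\int_{B^3}1_{B_v}\,dv,\qquad 1_{hB}=\int_{B^3}1_{B_vv}\,dv.$$
So (c) follows from (2.1) and the multiplicity bound.

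Let $\theta_x$ be the image in $\mathbb P(\mathfrak r)$ of the measure $\max(|w|,\delta)^{-\kappa}\,d\nu_x(w)$ on $W\setminus\{0\}$. The map $\mathrm{Ad}(h)$ changes the weight by a factor $1+O(\kappa)$. By (a) and (c),
$$\|h\theta_{xh}-\theta_x\|\le C\kappa\|\theta_x\|+CN_0\qquad(x\in X_r).$$

Put $\bar\theta_x=\theta_x/\max(\|\theta_x\|,N_0/\eta)$. On $X_r$ we then have
$$\|h\bar\theta_{xh}-\bar\theta_x\|\le\frac{2\|h\theta_{xh}-\theta_x\|}{\max(\|\theta_x\|,N_0/\eta)}\le C\kappa\|\bar\theta_x\|+C\eta.$$
By (2.1), the measure $\Theta=\int\bar\theta_x\,d\mu(x)$ satisfies $\|h\Theta-\Theta\|\le C\kappa\|\Theta\|+C\eta$.

The group $H$ preserves no probability measure on $\mathbb P(\mathfrak r)$. By compactness, $\sup_{h\in B}\|h\Theta-\Theta\|\ge c\|\Theta\|$. For small $\kappa$ we conclude that $\|\Theta\|\le C\eta$.

Hence $\|\theta_x\|\le N_0/\eta$ outside a set of measure $C\eta$. Together with (b), this gives the lemma. ∎

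*Proof of Proposition 3.1.* Put $\eta=c_0/Q$, with $c_0$ small and absolute. Write
$$f_s(x)=f(xu_{is}),\qquad A_Tf(x)=\frac1T\int_0^Tf(xu_r)\,dr.$$

**Step 1: horospheres.** Fix a smooth probability density $\psi$ supported in $[1,2]$. Put
$$f^\pm=\int f_{\pm Ls^2}\,\psi(s)\,ds,\qquad \hat f^\pm(x)=\int f^\pm(xu_{Ls})\psi(s)\,ds.$$
With $e^\tau=L$, the number $\hat f^\pm(x)$ is the average of $f(xa_\tau u_za_{-\tau})$ against a fixed smooth density in $z\in\mathbb C$.

Apply Margulis's thickening argument. Thicken this piece of horosphere by a bump of radius $\beta$ in the lower triangular group, and smooth $f$ at scale $\beta$. If $xa_\tau\in X_r$, then (3.1) gives
$$|\hat f^\pm(x)-\langle f\rangle|\le CQ\beta+(Qe^r/\beta)^CL^{-c\lambda}.$$

Take $\beta=\eta^6$, $e^r=\eta^{-C}$, and then $L=Q^{C/\lambda}\ge1/\eta$, with large enough constants. By Lemma 2.1 and (2.1),
$$\|\hat f^\pm-\langle f\rangle\|_{L^1(\mu)}\le\eta^4.\tag{3.2}$$

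**Step 2: a stable range of times.** For a large absolute integer $C_1$, put
$$T_0=J=\lceil L\rceil^{C_1},\qquad T_{j+1}=T_j^{C_1}.$$
The hypothesis on $\epsilon$ allows us to assume $\epsilon\le1/T_{J+1}$.

Let $\mathcal N$ be an $\eta^6$-net in $[ -4L,4L]$, and put $e_j=\sum_{s\in\mathcal N}\|A_{T_j}f_s\|^2_{L^2(\mu)}$. Some $j<J$ has $e_j-e_{j+1}\le|\mathcal N|/J$. Write $T=T_j$, $T'=T_{j+1}$ and $g_s=A_Tf_s$.

By (2.1),
$$\frac1{T'}\int_0^{T'}\|g_s(\cdot\,u_v)-A_{T'}g_s\|_2^2\,dv=\|g_s\|_2^2-\|A_{T'}g_s\|_2^2+O(\epsilon\log T').$$
Also $\|A_{T'}g_s-A_{T'}f_s\|_\infty\le2T/T'$. So there is $v_0\in[0,T']$ such that the operator $A'g(x)=A_{T'}g(xu_{-v_0})$ satisfies
$$\sum_{s\in\mathcal N}\|A_Tf_s-A'f_s\|_2^2\le C|\mathcal N|\Big(\frac1J+\frac T{T'}+\epsilon\log T'\Big)\le\eta^{12}.$$
Therefore $\mathcal E=\sup_{|s|\le4L}|A_Tf_s-A'f_s|$ has $\mu(\mathcal E)\le\eta^4$.

Call $x$ *good* if both of the following hold:

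- $|A'f^\pm(x)-\langle f\rangle|\le\eta$ for both signs.
- $A_{v}\mathcal E(x)\le\eta$ for all $0<v\le T'$.

The points that are not good have measure at most $C\eta^3$. For the first condition, use (3.2), (2.1) and $\|A'f^\pm-A'\hat f^\pm\|_\infty\le CL/T'$. For the second, use (2.1) and the Hardy–Littlewood maximal inequality on orbit segments of length $2T'$.

**Step 3: shearing.** For $w\in\mathfrak r$, let $iq(w)$ be its lower left entry. By the sublevel estimate for polynomials, there is an absolute $C_2$ with the following property. For each $w'\ne0$, the vector $w=\mathrm{Ad}(h^{-1})w'$ satisfies
$$|q(w)|\ge\eta^{C_2}|w|\tag{3.3}$$
for all $h\in B$ outside a set of measure $\eta$.

*Claim. Suppose $x$ and $y=x\exp w$ are good, $w$ satisfies (3.3), and $1/T'\le|w|\le CT^{-4}$. Then $|A'f(y)-\langle f\rangle|\le C\eta$.*

Put $q=q(w)$, $T_*=(L/|q|)^{1/2}$ and $s(v)=-qv^2$. If $C_1$ is large, then
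$$cT^2\le T_*\le\eta T',\qquad T_*|w|\le1/T.$$

Let $v\in[T_*,2T_*]$ and $v'\in[0,T]$. The matrix $u_{-v-v'}wu_{v+v'}$ differs by $O(L/T)$ from the strictly upper triangular matrix with entry $is(v)$. Exponentiating gives
$$d\big(yu_{v+v'},\,xu_{v+v'}u_{is(v)}\big)\le CL^3/T.$$
Thus $|A_Tf(yu_v)-A_Tf_{s(v)}(xu_v)|\le\eta$.

Average this over $v$ with density $\psi(v/T_*)/T_*$. Since both points are good, replacing $A_T$ by $A'$ costs $O(\eta)$. Since $T_*\le\eta T'$, deleting $u_v$ then costs $O(\eta)$. We obtain $A'f(y)=A'f^\pm(x)+O(\eta)$ for one of the two signs, which proves the claim.

**Step 4: finding a pair.** Suppose $|\mu(f)-\langle f\rangle|>1/Q$. By (2.1), the set $Y$ of good points with $|A'f-\langle f\rangle|>1/(2Q)$ has measure at least $4\eta$.

Put $\delta=T'^{-1/2}$, and keep $r$ from Step 1. Let $E$ consist of the $z\in X_r$ such that:

- $|\{h\in B:zh\in Y\}|\ge2\eta$;
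- $|\{h\in B^2:zh\text{ is not good}\}|\le\eta/2$;
- $\nu_z\{|w|\le\delta\}\le\eta^{-C}\delta^\kappa$.

By (2.1), Markov's inequality and Lemma 3.2 applied with $\eta^2$, we have $\mu(E)\ge\eta$.

Cover $X_r$ by $Ce^{2r}VT^{24}$ sets of diameter $T^{-4}$. One of them meets $E$ in a set $E'$ of measure at least $T^{-25}$. Fix $x\in E'$. For large $C_1$ we have $\nu_x\{|w|\le\delta\}<T^{-25}$. Hence some $y\in E'$ has the form
$$y=xh_0\exp w',\qquad h_0\in B,\quad c\delta\le|w'|\le CT^{-4}.$$

By the definition of $E$, there is $h\in B$ such that $yh\in Y$, the point $xh_0h$ is good, and $\mathrm{Ad}(h^{-1})w'$ satisfies (3.3). The claim applies to $xh_0h$ and $yh$. It contradicts $yh\in Y$ when $c_0$ is small. ∎

**Proof of Theorem A′ in infinite volume.** Take $f=\min(1,(r_0+1-b_2)^+)$, with $r_0$ large and absolute. Its support has volume at most $CV$, and $\langle f\rangle=0$. A $(1/\mathcal A)$-Følner domain would have $\mu(f)\ge3/4$ by Lemma 2.1. This contradicts Proposition 3.1 with $Q=CV$, since $\lambda\ge cV^{-2}$. ∎

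## 4. Arithmetic data

In Sections 4 and 5, $\Gamma$ is a non-arithmetic lattice, lifted to $\mathrm{SL}_2(\mathbb C)$. Conjugate it so that $o$ lies over the thick part. Put $R=V+\log(1/\ell)$.

Let $Z\subset\mathbb H^3$ be the complement of the horoballs lying at depth greater than 1 in the Margulis cusps. Give $Z$ its path metric $d_Z$. We use the following consequences of the thick–thin decomposition.

- The thick part is connected and is covered by $CV$ balls of a fixed small radius.
- Tubes have radius at most $C+\log(1/\ell)$. Hence $\Gamma\backslash Z$ has diameter at most $CR$.
- The boundary tori of $\Gamma\backslash Z$ have systole comparable to 1 and reduced bases of length at most $CV$.

Put $S=\{\gamma:d_Z(o,\gamma o)<CR\}$, with $C$ large. Then $|S|\le e^{C'R}$. Since $Z$ is simply connected, $S$ generates $\Gamma$, with defining relations of the form $ab=c$ [BH, I.8.10].

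Below, $\mathbb K$ is either $\mathbb C$ or a finite extension of $\mathbb Q_p$ with its normalized absolute value. We give $\mathbb K^2$ the Euclidean or maximum norm, respectively, and matrices the operator norm.

**Lemma 4.1.** *Let $D=\lceil\exp_3(CR)\rceil$, with $C$ large. There are a field $\mathbb K$ and homomorphisms $\rho_1,\rho_2:\Gamma\to\mathrm{SL}_2(\mathbb K)$, with $\rho_1$ unbounded, such that:*

1. *For every plane $P$, some nonzero $\phi_P\in M_2(\mathbb K)$ satisfies $\rho_2(\gamma)\phi_P=\phi_P\rho_1(\gamma)$ for all $\gamma\in\Gamma_P$.*
2. *$\log\|\rho_i(\gamma)\|\le D\,d(o,\gamma o)$ for all $\gamma$.*
3. *If $\rho_i$ is unbounded, then $\max_{s\in S}\|\rho_i(s)\nu-\nu\|\ge1/D$ for every probability measure $\nu$ on $\mathbb P^1(\mathbb K)$. If $\rho_i$ is bounded, then $\|\rho_i(\gamma)\|\le D$ for all $\gamma$.*
4. *Some $\gamma\in S^7$ has $|\mathrm{tr}^2\rho_1(\gamma)-\mathrm{tr}^2\rho_2(\gamma)|\ge1/D$. If $\mathbb K=\mathbb C$, then each of $|\mathrm{tr}^2\rho_1(\gamma)-\mathrm{tr}^2\gamma|$ and $|\mathrm{tr}^2\rho_1(\gamma)-\mathrm{tr}^2\bar\gamma|$ is also at least $1/D$ for some $\gamma\in S^7$.*

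*Proof.* **Heights.** Choose non-commuting $a,b\in S$. They have no common eigenvector. Conjugate the inclusion to a representation $\iota$ such that $\iota(a)$ is upper triangular with upper right entry 1, and $\iota(b)$ is lower triangular. There are only finitely many such conjugates.

Consider the $n=4|S|$ matrix entries as unknowns. Impose this normalization, determinant one, the defining relations, and the traces $\pm2$ of the parabolic elements of $S$. These equations have degree at most 2 and bounded integer coefficients. By local rigidity [We, Ga], $\iota$ is an isolated solution.

The Bézout and arithmetic Bézout inequalities [KPS, §2] show that an isolated solution of such a system has degree at most $2^n$ and logarithmic height at most $e^{Cn}$. Let $F$ be the field generated by the entries of $\iota$ and their complex conjugates.

Now consider a nonzero number obtained from these entries by boundedly many field operations, square roots and Galois conjugations. By Liouville's inequality, its absolute value at every place lies in $[1/D_0,D_0]$, where $D_0=\exp_3(CR)$. We will take $D$ larger than a fixed power of $D_0$.

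**The representations.** The invariant trace field $\mathbb Q(\mathrm{tr}^2\gamma:\gamma\in\Gamma)$ is not real. A lattice is arithmetic exactly when this field has one complex place, all traces are integral, and the invariant quaternion algebra ramifies at all real places [MR, Theorem 8.3.2].

Since $\Gamma$ is not arithmetic, there is an embedding $\sigma:F\to\mathbb K$ with $\sigma\iota(\Gamma)$ unbounded. Either $\mathbb K$ is the completion of $F$ at a finite place, or $\mathbb K=\mathbb C$ and $\sigma$ is neither the identity nor complex conjugation on the invariant trace field. Put
$$\rho_1=\sigma\iota,\qquad \rho_2=\sigma\bar\iota.$$

**(1)** We have $\iota(\Gamma_P)\subset g\,\mathrm{SL}_2(\mathbb R)g^{-1}$ for some $g$. The linear equations $\bar\iota(\gamma)\phi=\phi\,\iota(\gamma)$, for $\gamma\in\Gamma_P$, have the solution $\bar gg^{-1}$. So they have a nonzero solution over $F$. Apply $\sigma$.

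**(2)** Cut the geodesic $[o,\gamma o]$ into $O(1+d(o,\gamma o))$ pieces. Each piece is either a segment in $Z$ of length at most 1, or a chord of a horoball. Attach to each division point a $d_Z$-nearest orbit point.

Across a piece of the first kind, the corresponding group elements differ by an element of $S$. Across a chord of length $l$, they differ by $\beta_1^{m_1}\beta_2^{m_2}s$. Here $s,\beta_1,\beta_2\in S$, the $\beta_j$ are parabolic, and $|m_j|\le Ce^{l}$.

Each $\rho_i(\beta_j)$ is unipotent up to sign, so $\|\rho_i(\beta_j)^m\|\le C(1+|m|)D_0$. Multiplying these estimates proves (2), since $d(o,\gamma o)\ge c$ for $\gamma\neq1$.

**(3)** Suppose $\rho=\rho_i$ is unbounded. We claim that $\rho(\gamma)$ has an eigenvalue of absolute value greater than 1 for some $\gamma\in S^4$.

In the $p$-adic case this is Serre's lemma for actions on trees. In the complex case, suppose the claim fails. Then all traces are real, because they are rational polynomials in the traces of words of length at most 3. The unbounded irreducible group $\rho(\Gamma)$ is therefore conjugate into $\mathrm{SL}_2(\mathbb R)$. There, $|\mathrm{tr}\rho(a)|\le2$ and the absence of a common eigenvector force $\mathrm{tr}\rho([a,b])>2$. This is a contradiction.

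Choose $s\in S$ such that $\gamma$ and $s\gamma s^{-1}$ have no common eigenvector. By Liouville's inequality, the four eigenlines of their images are $D_0^{-1}$-separated, and the larger eigenvalue has absolute value at least $1+D_0^{-1}$.

Take disjoint balls of radius $c/D_0$ about the four eigenlines. The $\lceil D_0^2\rceil$-th power of each of the two elements maps the complement of its repelling ball into its attracting ball. One of the two pairs of balls has $\nu$-mass at most $1/2$, so the corresponding power moves $\nu$ by at least $1/2$. The triangle inequality gives the first assertion.

If $\rho$ is bounded, all its traces have absolute value at most 2. Pair $\rho(\gamma)$ under the trace form with the basis $1,\rho(a),\rho(b),\rho(ab)$. Cramer's rule then gives $\|\rho(\gamma)\|\le D$.

**(4)** The trace of any word in $3\times3$ matrices is a rational polynomial in traces of words of length at most 7 [Pr]. Since $\mathrm{tr}\,\mathrm{Ad}\gamma=\mathrm{tr}^2\gamma-1$, the numbers $\mathrm{tr}^2\gamma$ with $\gamma\in S^7$ generate the invariant trace field. So each of the stated differences is nonzero for some $\gamma\in S^7$. Apply Liouville's inequality. ∎

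## 5. Quantitative superrigidity

### 5.1 A test function

For $p\in\mathbb H^3$ and $\phi\in M_2(\mathbb K)$, put
$$\|\phi\|_p=\sup_{\gamma\in\Gamma}e^{-2D\,d(p,\gamma o)}\|\rho_2(\gamma)^{-1}\phi\rho_1(\gamma)\|.$$
By Lemma 4.1(2), this is a $\Gamma$-equivariant family of norms with $\|\phi\|_{\gamma o}=\|\rho_2(\gamma)^{-1}\phi\rho_1(\gamma)\|$. The function $p\mapsto\log\|\phi\|_p$ is $2D$-Lipschitz. Define
$$\Phi_t(\Gamma g)=\min_{\phi\ne0}\int_{\mathrm{PSO}(2)}\log\frac{\|\phi\|_{gka_to}}{\|\phi\|_{go}}\,dk.$$
For $t\ge1$ we have $|\Phi_t|\le2Dt$, and $\Phi_t$ is $CDe^t$-Lipschitz.

**Proposition 5.1.** *There is $t\in[1,\exp(D^C)]$ with $\langle\Phi_t\rangle\ge1$.*

**Proof of Theorem A′ in finite volume.** Let $\Omega$ be $\epsilon$-Følner. By Lemma 4.1(1), the function $b(\Gamma g)=\log\|\phi_P\|_{go}$ is well defined on the frames adapted to $\Sigma_P$.

Put $h=a_t\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$ and $v(x)=b(xh)-b(x)$. Since $h^2=1$ in $G$, we have $v(xh)=-v(x)$. Also $|v|\le2Dt$. Rotation invariance of $\mu$ and (2.1) give
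$$\mu(\Phi_t)\le\mu(v)\le CDt^2\epsilon.$$

Take $t$ from Proposition 5.1. Apply Proposition 3.1 to $\Phi_t/(2Dt)$, with $Q=CDe^t$. We obtain a contradiction when $\epsilon\le1/\exp_2(Q^{C/\lambda})$. Since $t\le\exp_4(CR)$ and $\lambda\ge cV^{-2}$, it suffices that $\epsilon\le1/\exp_7(C'R)$. ∎

It remains to prove Proposition 5.1.

### 5.2 Growth

Choose measurably and equivariantly $\gamma_p\in\Gamma$ such that $\gamma_po$ is a nearest orbit point to $p$. Put
$$c_i(\Gamma g,t)=\rho_i(\gamma_{go}^{-1}\gamma_{ga_to}).$$
The shape of the cusps shows that, for Haar-random $\Gamma g$,
$$\mathbb P\big(d(go,\Gamma o)>r\big)\le D^Ce^{-2r}.\tag{5.1}$$

The next lemma is a version of the Furstenberg–Guivarc'h argument for positivity of Lyapunov exponents.

**Lemma 5.2.** *If $\rho_i$ is unbounded, then $\big\langle\|c_i(\cdot,t)\|^{-4}\big\rangle\le2e^{-t/D^C}$.*

*Proof.* Let $\pi$ be the unitary representation of $\Gamma$ on $L^2(\mathbb K^2)$ given by $\rho_i$. Project $|v|^2$ to $\mathbb P^1(\mathbb K)$ and use Lemma 4.1(3). This gives
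$$\|v\|\le2D\max_{s\in S}\|\pi(s)v-v\|.$$

Let $U:\mathbb H^3\to L^2(\mathbb K^2)$ be equivariant, with energy $E=\int_M\|dU\|^2$. Let $v$ be its mean on $\mathcal B=B(o,CR)$. The Poincaré constant of $\mathcal B$ and the multiplicity of $\mathcal B\to M$ are at most $e^{C'R}$. Hence $\int_{\mathcal B}\|U-v\|^2\le D^CE$.

Comparing the unit balls about $o$ and $so$ gives $\|\pi(s)v-v\|^2\le D^CE$ for $s\in S$. Therefore $\int_{\mathcal B}\|U\|^2\le D^CE$. The Dirichlet spectrum of a cusp starts at 1, so a cutoff gives $\int_M\|U\|^2\le D^CE$.

Thus the Laplacian on equivariant maps is at least $D^{-C}$. At the spectral value $1-s^2$, the spherical mean of radius $t$ acts by $\sinh(st)/(s\sinh t)$. Its norm is therefore at most $2e^{-t/D^C}$.

Apply this bound to $U(p)=\pi(\gamma_p)1_O$, where $O$ is the unit ball of $\mathbb K^2$. The lemma follows because $\operatorname{vol}(O\cap AO)\ge\|A\|^{-4}\operatorname{vol}O$ for $A\in\mathrm{SL}_2(\mathbb K)$. ∎

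### 5.3 Bookkeeping

Suppose Proposition 5.1 fails for every absolute $C$. Then there is a sequence of lattices, indexed by $j$, such that
$$\langle\Phi_t\rangle<1\quad\text{for }1\le t\le4^N,\qquad N=D^j.$$
All objects, including $D$ and $\mathbb K$, now depend on $j$.

Put $a(t)=\sum_i\langle\log\|c_i(\cdot,t)\|\rangle$. Then $0\le a(2t)\le2a(t)$ and $a(1)\le D^C$. By telescoping $a(2^n)/2^n$, we can fix $t\in[2^N,4^N]$ with
$$2a(t)-a(2t)\le tD^C/N.\tag{5.2}$$

We use the following terms.

- A sequence of nonnegative numbers is *tiny* if, for each $m$, it is at most $D^{-m}$ for all large $j$.
- An event is *likely* if its complement has tiny probability.
- A random variable $Y$ is *moderate* if $|Y|\le e^{\varsigma t}$ is likely for some tiny $\varsigma$. Equivalently, $|Y|\le e^{t/D^m}$ is likely for every fixed $m$.
- $Y$ is *negligible* if $|Y|\le e^{-t/D^m}$ is likely for some fixed $m$. We write $Y\approx Y'$ if $Y-Y'$ is negligible.
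- $Y$ is a *unit* if both $Y$ and $1/Y$ are moderate.

The moderate variables form a ring, and the negligible ones form a proper ideal. Anything bounded by $\exp(N^C)$ is moderate. By Fubini, in finitely many likely statements we may freeze one variable at a suitable value, depending on $j$, and the statements remain likely.

Let $\mathbb F$ be the quotient of the ring of moderate deterministic sequences in $\mathbb K$ by a maximal ideal containing the negligible ones. It is a field in which units are nonzero.

We also need to change variables in random configurations. Call a random point of a semialgebraic manifold *generic* if it is the image of a point with semialgebraic probability density under a semialgebraic map that is almost everywhere a submersion. These data must be independent of $j$.

If $Y,Y'$ are generic and the density of $Y'$ is positive almost everywhere, then for all measurable $E$,
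$$\mathbb P(Y\in E)\le C\,\mathbb P(Y'\in E)^c.\tag{5.3}$$
This is a consequence of Łojasiewicz's inequality. After discarding probability $s$, the coarea formula bounds the density of $Y$ above by $Cs^{-C}$. The density of $Y'$ has a positive semialgebraic minorant, which at $Y$ is at least $cs^C$ outside probability $s$. Optimizing $s$ gives (5.3).

So a statement that is likely for $Y'$ is likely for every generic $Y$. Unless stated otherwise, random points of $\hat{\mathbb C}=\partial\mathbb H^3$ are independent and have the spherical law.

### 5.4 Proof of Proposition 5.1

Let $g\in G$ have density proportional to $e^{-3d(o,go)}=\|g\|^{-6}$. The density of $\Gamma g$ with respect to the Haar probability measure lies between $ce^{-3d(go,\Gamma o)}$ and $CV$. By (5.1), the two measures on $X$ have the same likely events.

Write $g^\pm$ for the endpoints of the geodesic $s\mapsto ga_so$. Let $\omega$ be the determinant form on $\mathbb K^2$. On unit vectors, $|\omega|$ defines a metric on $\mathbb P^1(\mathbb K)$.

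For $A\in\mathrm{SL}_2(\mathbb K)$, let $e(A)$ be a longest column, scaled to have norm 1. Then
$$|\omega(e(A),Av)|\le C|v|/\|A\|.\tag{5.4}$$

**Step 1: approximate boundary maps.** Let $\xi_t$ be the point at distance $t$ from $o$ towards $\xi\in\hat{\mathbb C}$. Define
$$\Psi_i(\xi)=e(\rho_i(\gamma_{\xi_t})),\qquad A_i(g)=\rho_i(\gamma_{ga_to}).$$
We claim that, if $\rho_i$ is unbounded, then:

- (a) $\|A_i(g)\|^{-1}\approx0$ and $\omega(e(A_i(g)),\Psi_i(g^+))\approx0$.
- (b) $\omega(\Psi_i(\gamma\xi),\rho_i(\gamma)\Psi_i(\xi))\approx0$ for $\gamma\in S^7$.
- (c) $\omega(\Psi_i(\xi),\Psi_i(\xi'))$ is a unit for generic pairs $(\xi,\xi')$.

It is likely that $d(o,go)\le N$ and $d(ga_{\pm t}o,\Gamma o)\le N$. By Lemma 4.1(2), $\rho_i(\gamma_p^{-1}\gamma_{p'})$ is moderate whenever $d(p,\Gamma o)$ and $d(p,p')$ are $O(N)$. Lemma 5.2 now gives the first part of (a).

The distance between asymptotic rays does not increase. Hence
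$$d(ga_to,(g^+)_t)\le d(o,go),\qquad d(\gamma\xi_t,(\gamma\xi)_t)\le d(o,\gamma o).$$
With (5.4), these inequalities give the rest of (a), and (b).

For (c), put $A=A_i(g)$ and $A'=\rho_i(\gamma_{ga_{-t}o})$. By (5.2) and Markov's inequality, $\|A\|\|A'\|/\|A'^{-1}A\|$ is moderate. Up to sign, the entries of $A'^{-1}A$ are values of $\omega$ on columns of $A'$ and $A$. So (5.4) gives
$$\frac{\|A'^{-1}A\|}{\|A\|\|A'\|}\le C\big(|\omega(e(A),e(A'))|+\|A\|^{-2}+\|A'\|^{-2}\big).$$
Thus (c) holds for $(g^+,g^-)$. By (5.3), it holds for every generic pair.

**Step 2: a relation on circles.** Choose a minimizer $\phi=\phi_g$ in the definition of $\Phi_t$, measurably and equivariantly up to scalars, with $\|\phi\|=1$. Let $k\in\mathrm{PSO}(2)$ be uniform. Put
$$A_i=A_i(gk),\qquad n=\|A_2^{-1}\phi A_1\|,\qquad Y=\log\frac{\|\phi\|_{gka_to}}{\|\phi\|_{go}}.$$
Then $e^Y/n$ is a unit, $|Y|\le2Dt$, and the Haar mean of $Y$ is less than 1. It follows that
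$$\text{if }1/n\text{ is moderate, then }n\text{ is moderate.}\tag{5.5}$$
Indeed, the hypothesis makes the Haar mean of $Y^-/t$ tiny. Then the mean of $Y^+/t$ is tiny too, and Markov's inequality applies.

The singular value decomposition of $\phi$ gives unit vectors $v_1,v_2$, depending only on $g$, such that for unit vectors $x$,
$$\phi x=\omega(v_1,x)v_2+O(|\det\phi|),\qquad|\phi x|\ge|\omega(v_1,x)|.$$

If $\rho_i$ is unbounded, then $\omega(v_i,e(A_i))$ is a unit. To see this, let $k'$ be an independent copy of $k$. Conditioning on $g$ and using Cauchy–Schwarz,
$$\mathbb P\big(|\omega(v_i,\Psi_i((gk)^+))|<s\big)^2\le\mathbb P\big(|\omega(\Psi_i((gk)^+),\Psi_i((gk')^+))|<2s\big).$$
Now apply (a) and (c).

Suppose $\rho_2$ is bounded along a subsequence. Then $n\ge cD^{-1}\|A_1\||\omega(v_1,e(A_1))|$, so $1/n\approx0$. This contradicts (5.5). We may therefore assume that both representations are unbounded.

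We have $|\det\phi|\le n^2$ and
$$|\omega(e(A_2),\phi\,e(A_1))|\le\frac{Cn}{\|A_1\|\|A_2\|}.\tag{5.6}$$
So the unit $\omega(e(A_2),v_2)\,\omega(v_1,e(A_1))$ has absolute value at most $C(n+n^2)$. Hence $1/n$ is moderate, and by (5.5) so is $n$. Now (5.6) and (a) give
$$\omega(\Psi_2(\xi),\phi_g\Psi_1(\xi))\approx0,\qquad \xi=(gk)^+.$$

Take four independent rotations $k_l$, and put $\xi_l=(gk_l)^+$. A linear functional of norm comparable to 1 is negligible on the four vectors $\Psi_1(\xi_l)\otimes\Psi_2(\xi_l)\in\mathbb K^4$. Their determinant is therefore negligible.

Write $\omega_i^{lm}=\omega(\Psi_i(\xi_l),\Psi_i(\xi_m))$. Expanding the determinant gives
$$\omega_1^{12}\omega_1^{34}\omega_2^{23}\omega_2^{41}\approx\omega_2^{12}\omega_2^{34}\omega_1^{23}\omega_1^{41}.\tag{5.7}$$
By (5.3), this holds for every generic concyclic quadruple.

**Step 3: difference quotients depend only on direction.** The law of $(\xi_1,\dots,\xi_4)$ is rotation invariant. Freeze $\xi_1$ at a point for which (c) and (5.7) remain likely, and rotate this point to $\infty$. Conjugate each $\rho_i$ by an isometry of $\mathbb K^2$ so that $\Psi_i(\infty)$ represents $\infty\in\mathbb P^1(\mathbb K)$.

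Let $f_i(z)\in\mathbb K$ be the affine coordinate of $\Psi_i(z)$. Here and below, undefined values are assigned arbitrarily. By (c), $f_i(z)$ is moderate and $f_i(z)-f_i(z')$ is a unit.

Elements of $S^7$ distort the spherical measure by at most $D^C$. So (b) becomes
$$f_i(\gamma z)\approx\rho_i(\gamma)\cdot f_i(z)\qquad(\gamma\in S^7),\tag{5.8}$$
where the denominator of the Möbius map on the right is a unit.

Put
$$\theta(z,z')=\frac{f_1(z)-f_1(z')}{f_2(z)-f_2(z')}.$$
Relation (5.7), with and without $\xi_1=\infty$, gives
$$\theta(z,z')\approx\theta(z',z'')\quad\text{for generic collinear triples},\tag{5.9}$$
$$\theta(p_1,p_2)\theta(p_3,p_4)\approx\theta(p_2,p_3)\theta(p_4,p_1)\quad\text{for generic concyclic quadruples}.\tag{5.10}$$

Let $\mathrm{dir}(h)=h/\bar h$, a point of the unit circle $\mathbb T$. Take $\alpha_1,\alpha_2,\alpha_3$ independent and uniform in $\mathbb T$, and put $\alpha_4=\alpha_1\alpha_3/\alpha_2$. Take independent random $z_l\in\mathbb C$ and independent real Cauchy variables $r_l$. Put $z_l'=z_l+r_l\sqrt{\alpha_l}$, using a fixed branch of the square root.

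Let $L_l$ be the line through $z_l$ and $z_l'$, and let $p_l=L_{l-1}\cap L_l$, with indices modulo 4. Since $\alpha_1\alpha_3=\alpha_2\alpha_4$, the cross-ratio of the $p_l$ is real. They form a generic concyclic quadruple.

Each $(z_l,z_l',p_l,p_{l+1})$ is a generic collinear quadruple. Two applications of (5.9) give $\theta_l:=\theta(z_l,z_l')\approx\theta(p_l,p_{l+1})$. By (5.10),
$$\theta_1\theta_3\approx\theta_2\theta_4.$$

In particular, replacing $(z_1,r_1)$ by an independent copy changes $\theta_1$ negligibly. Freeze that copy. We obtain a function $\chi:\mathbb T\to\mathbb K^\times$ such that
$$\theta(z,z')\approx\chi(\mathrm{dir}(z-z')),\qquad \frac{\chi(\alpha\alpha'')}{\chi(\alpha'\alpha'')}\approx\frac{\chi(\alpha)}{\chi(\alpha')},\tag{5.11}$$
where $\alpha,\alpha',\alpha''$ are independent and uniform.

**Step 4: $\chi(\alpha)-\chi(\alpha')$ is a unit.** Fix $\beta\in\mathbb T$. The triple $(\alpha\beta,\alpha'\beta,\alpha''/\beta)$ has the same law as $(\alpha,\alpha',\alpha'')$. Applying (5.11) to both triples gives
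$$\chi(\alpha\beta)/\chi(\alpha)\approx\chi(\alpha'\beta)/\chi(\alpha'),$$
with errors and failure probabilities uniform in $\beta$.

Freeze $\alpha'$, measurably in $\beta$. We get units $\psi(\beta)$ with $\chi(\alpha\beta)\approx\psi(\beta)\chi(\alpha)$, uniformly in $\beta$. It follows that $\psi(\beta\beta')/(\psi(\beta)\psi(\beta'))-1$ is negligible, uniformly over all $\beta,\beta'$.

It suffices to show that $\psi(\beta)-1$ is a unit for uniform random $\beta$. Suppose it is not. Then, for some $m$ and along a subsequence, the set
$$\{\beta:|\psi(\beta)-1|\le e^{-t/D^m}\}$$
has measure at least $D^{-m}$. Pass to that subsequence.

Raikov's inequality states that $|EE'|\ge\min(1,|E|+|E'|)$ for nonempty compact $E,E'\subset\mathbb T$. So every point of $\mathbb T$ is a product of $O(D^m)$ elements of the set above. Thus $\sup|\psi-1|\approx0$.

Consequently $\chi(\alpha)\approx u$ for a deterministic unit $u$. By (5.11), $f_1(z)\approx uf_2(z)+u'$, with $u'$ deterministic and moderate.

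Let $\gamma$ be the first element in Lemma 4.1(4). Use (5.8) at three independent points, and freeze them. Over $\mathbb F$, the affine map $l(x)=ux+u'$ satisfies $\rho_1(\gamma)\circ l=l\circ\rho_2(\gamma)$ at three distinct points, and hence identically. So $\mathrm{tr}^2\rho_1(\gamma)=\mathrm{tr}^2\rho_2(\gamma)$ in $\mathbb F$. Their difference is a unit, which is a contradiction.

**Step 5: $f_1$ is nearly affine.** For generic $(z,h,h')$, put
$$\Delta_i=f_i(z+h+h')-f_i(z+h)-f_i(z+h')+f_i(z).$$
Apply (5.11) to the two pairs of opposite sides of this parallelogram. We get
$$\Delta_1\approx\chi(\mathrm{dir}\,h)\Delta_2,\qquad \Delta_1\approx\chi(\mathrm{dir}\,h')\Delta_2.$$
By Step 4, $\Delta_2\approx0$, and so $\Delta_1\approx0$. Writing $f=f_1$, this says that
$$f(z+y)-f(z'+y)\approx f(z)-f(z')\tag{5.12}$$
for independent $z,z',y$.

Let $\zeta>0$ be a tiny upper bound for the failure probabilities of (5.12) and of the moderate bound on $f(z)$. Put $\varrho=\min(N,\zeta^{-1/200})$. Then $1/\varrho$ and $\varrho^{100}\zeta$ are tiny. Translation by $h$, with $|h|\le10\varrho$, distorts the spherical measure by at most $C\varrho^4$.

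So (5.12) also applies to $(z+h,z'+h,y-h)$, uniformly in such $h$. As in Step 4, we obtain uniformly moderate numbers $L(h)$ with
$$f(z+h)-f(z)\approx L(h),\qquad |L(h+h')-L(h)-L(h')|\le \tau.$$
The first relation is uniform in $|h|\le10\varrho$. The second holds whenever $|h|,|h'|,|h+h'|\le10\varrho$, with a single negligible $\tau$.

Suppose $\mathbb K$ is $p$-adic along a subsequence. The ultrametric inequality gives $|L(h)-pL(h/p)|\le \tau$. Hence $\sup|L|\le\max(\tau,|p|\sup|L|)$, so $\sup|L|\le \tau$. Then $f(z)\approx f(z')$, which contradicts (c).

We may thus assume $\mathbb K=\mathbb C$. Subtract from $L$ the real-linear map that agrees with it at $\varrho$ and $i\varrho$. Let $s$ be the supremum of the absolute value of the remainder on the square $|\mathrm{Re}\,h|,|\mathrm{Im}\,h|\le\varrho$. Doubling $h$ and reducing modulo $\varrho\mathbb Z[i]$ gives $2s\le s+C\tau$, as in Hyers's stability argument.

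So $s$ is negligible. Since $|z-z'|\le\varrho$ is likely, we conclude that
$$f(z)\approx l(z,\bar z),\qquad l(z,w)=az+bw+c,$$
with deterministic moderate coefficients. By (c), $a$ and $b$ are not both zero in $\mathbb F$.

**Step 6: contradiction.** Let $\gamma\in S^7$. Substitute the last formula into (5.8) and clear denominators. The result is a polynomial in $z,\bar z$ of bounded degree that is negligible on at least half of the unit disc. Its coefficients are therefore negligible.

Write $\Lambda$ for the Möbius map $\rho_1(\gamma)$. We have shown that
$$l(\gamma z,\bar\gamma w)=\Lambda(l(z,w))\quad\text{in }\mathbb F(z,w).$$
The field $\mathbb F$ now has characteristic zero.

Suppose $a\ne0$ in $\mathbb F$. If $b=0$, then $\Lambda$ is conjugate to $\gamma$. If $b\ne0$, applying $\partial_z\partial_w$ gives $\Lambda''=0$. Applying $\partial_z$ then shows that $\gamma$ and $\Lambda$ are affine with the same slope. In both cases, $\mathrm{tr}^2\rho_1(\gamma)=\mathrm{tr}^2\gamma$ in $\mathbb F$ for every choice of $\gamma\in S^7$.

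In the same way, $b\ne0$ implies $\mathrm{tr}^2\rho_1(\gamma)=\mathrm{tr}^2\bar\gamma$ in $\mathbb F$ for every such $\gamma$. Either conclusion contradicts Lemma 4.1(4).

This proves Proposition 5.1, and with it Theorem A. ∎

## 6. Proof of Theorem B

Lifting a domain to a finite cover preserves the ratio $|\partial\Omega|/|\Omega|$. So we may pass to finite-index subgroups of $\Gamma$ and use the setting of Section 2. By (2.2), it suffices to bound the Cheeger constants. Fix $d$ and use induction on $n\ge d$.

Suppose $\Omega_j\subset\Sigma_{P_j}$, where each $\Sigma_{P_j}$ has infinite volume and $|\partial\Omega_j|/|\Omega_j|\to0$. By Lemma 2.1 and (2.1), a subsequence of the measures $\mu_j=\mu_{\Omega_j}$ converges to an $H$-invariant probability measure $\mu$ on $X$.

We will use Furstenberg's lemma: an $H$-invariant probability measure on the projective space of a finite-dimensional real representation is supported on the fixed points.

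**The limit is $G$-invariant.** By Ratner's theorem [Ra], each ergodic component of $\mu$ is homogeneous. A closed subgroup containing $H$ preserves a geodesic subspace containing $\mathbb H^d$, and contains its connected isometry group [BFMS, §3.1].

Hence a component that is not $G$-invariant is carried by a set
$$Z_Q=\{\Gamma g:g\mathbb H^d\subset Q\},$$
where $Q$ is a proper geodesic subspace and $\Gamma_Q\backslash Q$ has finite volume. There are countably many such $Q$, and the $\Gamma$-translates of each are locally finite. We show that $\mu(Z_Q)=0$.

First suppose that infinitely many $P_j$ have a translate in $Q$. We may assume $P_j\subset Q$. By local finiteness, $\Gamma_{P_j}\cap\Gamma_Q$ has finite index in $\Gamma_{P_j}$. This contradicts the induction hypothesis for $\Gamma_Q$ acting on $Q$. So we may assume that no translate of any $P_j$ lies in $Q$.

Now suppose $\mu(Z_Q)>0$. Lift the measures to Radon measures $\hat\mu_j\to\hat\mu$ on $\Gamma_Q\backslash G$. The set $\{\Gamma_Qg:g\mathbb H^d\subset Q\}$ maps onto $Z_Q$ with finite, $H$-invariant multiplicity. It therefore has an $H$-invariant subset $Z'$ with $0<\hat\mu(Z')<\infty$.

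For nonnegative $\chi\in C_c(\Gamma_Q\backslash G)$ and $h\in H$, inequality (2.1) gives
$$\limsup_j\|(\chi\hat\mu_j)h-\chi\hat\mu_j\|\le2\|\chi-1_{Z'}\|_{L^1(\hat\mu)}.$$

In the hyperboloid model, define a positive semidefinite form on $\mathbb R^{d,1}$ by
$$q_g(v)=|\mathrm{pr}_{Q^\perp}(gv)|^2.$$
It depends $H$-equivariantly on $\Gamma_Qg$, and it is nonzero $\hat\mu_j$-almost everywhere. Push $\chi\hat\mu_j$ forward to the compact space of rays of such forms. Let $j\to\infty$, and then let $\chi\to1_{Z'}$ in $L^1(\hat\mu)$.

We obtain a nonzero invariant measure on that space. This contradicts Furstenberg's lemma, because the nonzero $H$-invariant forms are indefinite. (A related blow-up argument appears in [Mi].)

Thus $\mu$ is $G$-invariant, and $\Gamma$ is a lattice. If $n=d$, this is already a contradiction.

**Zariski closures.** For large $j$, the group $\Gamma_{P_j}$ acts irreducibly on the linear span of $P_j$. Otherwise the adapted frames over $\Sigma_{P_j}$ would map equivariantly to a Grassmannian of proper nonzero subspaces of $\mathbb R^{d,1}$. In the limit this would again contradict Furstenberg's lemma. Hence the Zariski closure of $\Gamma_{P_j}$ contains the connected isometry group of $P_j$.

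**Arithmetic lattices.** Suppose $\Gamma$ is arithmetic. In the defining $\mathbb Q$-group, take the identity component of the Zariski closure of the integral points stabilizing $P_j$. Up to finite index, its real points form a compact extension of $\mathrm{SO}_0(d,1)$, so it has no nontrivial rational characters. By the Borel–Harish-Chandra theorem, $\Sigma_{P_j}$ has finite volume. This is a contradiction.

**Non-arithmetic lattices.** If $n=3$, Theorem A gives a contradiction. Suppose $n\ge4$. After passing to a finite-index subgroup at the outset, $\Gamma$ lies in $\mathbf G(F)$. Here $F$ is the adjoint trace field, and $\mathbf G$ is connected, adjoint and absolutely simple.

We use the following result of [BFMS, Theorem 1.6 and §§3.2, 3.4]:

> If $\Gamma$ is non-arithmetic, there is a completion $\mathbb K$ of $F$ such that, for every faithful irreducible $\mathbb K$-representation $\mathcal V$ of $\mathbf G$, the bundle $\Gamma\backslash(G\times\mathbb P(\mathcal V))$ has no $H$-invariant probability measure projecting to Haar measure.

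Let $\mathfrak l_j$ be the Lie algebra of the Zariski closure of $\Gamma_{P_j}$. It is defined over $F$, nonzero and proper. The corresponding line in $\bigwedge^{\dim\mathfrak l_j}\mathfrak g(\mathbb K)$ is fixed by $\Gamma_{P_j}$, but not by $\mathbf G$.

This line projects nontrivially to a nontrivial irreducible summand $\mathcal V$, which is necessarily faithful. After passing to a subsequence, $\mathcal V$ does not depend on $j$.

The resulting $\Gamma_{P_j}$-fixed point of $\mathbb P(\mathcal V)$ defines an $H$-equivariant section of the bundle over the adapted frames of $\Sigma_{P_j}$. The lifts of the $\mu_j$ along these sections still satisfy (2.1). Since the fibre is compact, a subsequence converges to an $H$-invariant probability measure projecting to Haar measure. This contradicts the quoted result. ∎
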